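\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\Imn}{\operatorname{Im}}
\newcommand{\Ren}{\operatorname{Re}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
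\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sT}{\mathsf T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\bp}{\mathbf p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Scattering below the potential energy of the ground state]
{Scattering below the potential energy of the ground state for the
three-dimensional focusing energy-critical NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B40, 35B44, 49Q22}
\keywords{nonlinear Schr\"odinger equation, scattering, ground state,
almost periodic solutions, interaction Morawetz estimates, optimal transport}

\begin{document}
\begin{abstract}
We show that a solution of the focusing quintic Schr\"odinger equation in
$\dot H^1(\R^3)$ scatters whenever its $L^6$ norm stays uniformly below that
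of the ground state. The energy may be arbitrarily large, and neither
symmetry nor finite mass is assumed. This proves the three-dimensional case
of the kinetic energy conjecture of Killip and Visan, and it contains the
theorem of Su and Zhao below the ground-state energy. More generally, every
bounded solution that fails to scatter has, modulo symmetries, a nonzero weak
limit $v$ with $\|\nabla|v|\|_2^2\le\|v\|_6^6$. Above the ground-state energy
the stress tensor of a critical element has positive trace but may be
indefinite, so the known fixed-time coercivity estimates fail. The main step
proves that its long time averages are nevertheless nonnegative. For this we
use a virial identity whose vector field is obtained by optimal transport from
a two-dimensional marginal of the mass density. An interaction Morawetz
estimate with a slightly superlinear weight then excludes the critical element.
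\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}
This paper concerns the long-time behavior of solutions to
\begin{equation}\label{eq:nls}
 (\ii\partial_t+\Delta)u=-F(u),\qquad F(u)=|u|^4u,\qquad
 u(0)=u_0\in\dot H^1(\R^3).
\end{equation}
Solutions are continuous in $\dot H^1$, satisfy Duhamel's formula, and have
finite scattering size $S_I(u)=\int_I\int|u|^{10}$ on compact intervals. Each
datum has a maximal solution on an interval $(T_-,T_+)$, with conserved energy
$E(u)=\frac12\|\nabla u\|_2^2-\frac16\|u\|_6^6$. The size $S_{[0,T_+)}(u)$ is
finite exactly when $u$ \emph{scatters forward}, that is, when $T_+=\infty$ and
$e^{-\ii t\Delta}u(t)$ converges in $\dot H^1$ as $t\to\infty$. For these
facts, and for the small-data and stability theory, see \cite{CW,KM} and
\cite[Section~1]{KV}.

The ground state $W=(1+|x|^2/3)^{-1/2}$ is a stationary solution. It is
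extremal for the Sobolev inequality \cite{Aubin,Talenti}:
\begin{equation}\label{eq:sob}
 \|\nabla v\|_2^2\ge G^{2/3}\|v\|_6^2,\qquad
 G=\|\nabla W\|_2^2=\|W\|_6^6=3E(W).
\end{equation}
Su and Zhao \cite{SZ} proved scattering when $E(u_0)<E(W)$ and
$\|\nabla u_0\|_2<\|\nabla W\|_2$. These conditions imply
$\sup_t\|\nabla u(t)\|_2<\|\nabla W\|_2$. Killip and Visan
\cite[Conjecture~1.6]{KV} conjectured that this last bound suffices, whatever
the energy. We prove their conjecture in dimension three, under a weaker
hypothesis.

\begin{theorem}\label{thm:main}
Let $b<\|W\|_6$ and $E_0<\infty$. Every solution of \eqref{eq:nls} on an
interval $I$ with $E(u)\le E_0$ and $\sup_{t\in I}\|u(t)\|_6\le b$ satisfies
$S_I(u)\le C(b,E_0)$. In particular:
\begin{enumerate}
\item[(i)] if $\sup_{t\in I}\|\nabla u(t)\|_2\le B<\|\nabla W\|_2$, then
$S_I(u)\le C(B)$;
\item[(ii)] a maximal solution with
$\limsup_{t\to T_+}\|u(t)\|_6<\|W\|_6$ scatters forward.
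\end{enumerate}
\end{theorem}

The threshold is sharp because $W$ does not scatter. The proof does not use
the size of the solution, only the sign of its virial functional. It therefore
gives information on all bounded solutions.

\begin{theorem}\label{thm:profile}
Let $u$ be a maximal solution that is bounded in $\dot H^1$ on $[0,T_+)$ and
does not scatter forward. Then there are $t_n\to T_+$, $\lambda_n>0$,
$x_n\in\R^3$ and $v\ne0$ such that
\[
 \lambda_n^{1/2}u(t_n,x_n+\lambda_n\,\cdot\,)\rightharpoonup v
 \quad\text{in }\dot H^1,\qquad \|\nabla|v|\|_2^2\le\|v\|_6^6 .
\]
By \eqref{eq:sob}, $\|v\|_6\ge\|W\|_6$ and $\|\nabla v\|_2\ge\|\nabla W\|_2$.
\end{theorem}

Thus type II blowup, in finite or infinite time, concentrates at least the
potential energy of $W$ in a single bubble. We record two consequences of
Theorem~\ref{thm:main}. The first treats the endpoint of (i). It involves the
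Duyckaerts--Merle solution $W^-$ \cite{DM}, which converges to $W$ as
$t\to+\infty$.

\begin{corollary}\label{cor:end}
If $\|\nabla u(t)\|_2\le\|\nabla W\|_2$ on $[0,T_+)$, then either $u$ scatters
forward, or $u$ is $W$ or $W^-$ up to phase, scaling and spacetime translation.
\end{corollary}

The second is a condition on the data that allows arbitrarily large energy.
For radial data it is due to Duyckaerts and Roudenko \cite{DR}. Write
$p(v)=\Imn(\bar v\nabla v)$.

\begin{corollary}\label{cor:data}
Let $0\ne u_0\in\dot H^1$ with $xu_0\in L^2$. Then $u$ scatters forward if
\[
 \|u_0\|_6<\|W\|_6,\qquad \int x\cdot p(u_0)\ge0,\qquad
 E(u_0)-\frac{\bigl(\int x\cdot p(u_0)\bigr)^2}{2\|xu_0\|_2^2}<E(W).
\]
\end{corollary}

\begin{remark}
For an almost periodic solution, Theorem~\ref{thm:profile} says that the
closure of the normalized orbit contains a function with
$\|\nabla|v|\|_2^2\le\|v\|_6^6$. We do not prove that such solutions are
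stationary. The constants in Theorem~\ref{thm:main} are not effective.
\end{remark}

\subsection{Previous results and the anisotropy problem}
Kenig and Merle \cite{KM} proved scattering below the ground state for radial
solutions in dimensions three to five. Killip and Visan \cite{KV} proved their
conjecture in dimensions $d\ge5$, together with concentration of kinetic energy
at blowup, and Dodson \cite{Dodson} treated dimension four. The criterion in
terms of the potential energy was introduced in \cite{DR}, where it is proved
for radial solutions and for $d\ge5$. Duyckaerts, Kenig and Merle \cite{DKM}
showed that bounded nonscattering solutions have almost periodic weak limits.
They obtained a rigidity result with no size restriction for the wave equation,
and noted that no analogue was known for \eqref{eq:nls}.

For nonradial solutions in dimension three, the theorem of Su and Zhao
\cite{SZ} rests on a frequency-localized interaction Morawetz estimate in the
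line of \cite{CKSTT,KVq}; see also Chung and Han \cite{CH}. Chen and Wang
\cite{ChW} then reached the level $E(u)=E(W)$. Both \cite{SZ} and \cite{ChW}
need a pointwise-in-time inequality for the stress tensor
\begin{equation}\label{eq:stress}
 \sT(v)=\int_{\R^3}\Bigl(\Ren(\nabla\bar v\otimes\nabla v)
        -\tfrac13|v|^6\,\Id\Bigr)\dd x,\qquad
 \tr\sT(v)=\|\nabla v\|_2^2-\|v\|_6^6 .
\end{equation}
The reason is that the interaction form pairs $\sT$ with a matrix
$D^2k*|u|^2$, which an infinite-mass tail can make anisotropic. Su and Zhao
show that $\sT$ is positive definite below their thresholds. Chen and Wang show
that its trace on every plane is positive at the energy of $W$, given a gap in
the kinetic energy.

Both properties are lost under the hypothesis of Theorem~\ref{thm:main}(i).
Indeed, let $v=\alpha\sqrt{3/2}\,W(x_1,x_2,\frac32x_3)$ with
$\frac23<\alpha^2<\frac{12}{17}$. Then
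\[
 \|\nabla v\|_2^2=\tfrac{17}{12}\alpha^2G<G,\qquad
 \sT_{11}(v)=\sT_{22}(v)=\tfrac13\alpha^2G\bigl(1-\tfrac94\alpha^4\bigr)<0 .
\]
Only the trace of $\sT$ has a sign. The missing positivity has to come from
the evolution.

\subsection{Outline of the proof}
\paragraph{\textbf{\upshape The critical element.}}
A counterexample yields an almost periodic solution $u$, concentrated in a
core of size $\lambda(t)\le1$ around a point $x(t)$, with
$\tr\sT(u(t))\ge c_0>0$. Minimality forces its finite-mass limits to have zero
momentum.

\paragraph{\textbf{\upshape Positivity of the averaged stress.}}
Suppose that a long time average of $\sT$ has a negative eigenvalue. Since the
trace is positive, this average is invertible on some plane. A virial identity
then gives a contradiction if we can find a small Lipschitz field on that plane
which varies slowly in time and has divergence at least one at the core. No
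information on the path $x(t)$ is available. However, the marginal of $|u|^2$
on the plane is large at the core, and on average the mass moves slowly. We
obtain the field by projecting this marginal in the convex order. The
projection takes place in a Hilbert space, so the field moves no faster than
the mass.

This step was suggested by the theorem of De Philippis and Rindler \cite{DPR}
that a singular divergence-free matrix measure cannot have full rank, and by
Serre's use of Monge--Amp\`ere potentials as test functions \cite{Serre}.
Lipschitz fields with prescribed divergence on small sets are constructed in
\cite{DMM}. The structure of the projection is due to Gozlan and Juillet
\cite{GJ}, and its nonexpansiveness appears in \cite{AJ,KKN}. We prove what we
need about it.

\paragraph{\textbf{\upshape The spacetime estimate.}}
The averages of $\sT$ are nonnegative only up to a small error. To absorb that
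error we use the uniformly convex weight $|x-y|^{1+a}$ with $a$ small, which
costs a small power of the length of the time interval. A one-particle virial
estimate repays this loss. It shows that the core cannot linger in a ball, and
hence that the low frequencies of $u$ gain a power. We arrive at
$\int_I\|u\|_4^4\lesssim|I|^{1/3}$, and a double Duhamel argument gives $u=0$.
The uniform $L^4_x$ bound, the idea of a time-dependent radius, and the
cancellations in the truncation errors are taken from \cite{SZ}.

\subsection{Organization and notation}
Section~\ref{sec:red} constructs the critical element and states the two main
estimates. Section~\ref{sec:low} proves the low-frequency gain.
Sections~\ref{sec:field} and~\ref{sec:pos} construct the vector field and prove
positivity. Section~\ref{sec:mor} treats the interaction form, and
Section~\ref{sec:end} concludes.

A \emph{symmetry} is a map $v\mapsto\mu^{1/2}v(x_0+\mu\,\cdot\,)$. We write
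$P_L,P_{\le L},P_{>L}$ for smooth Littlewood--Paley projections, $Dq$ for the
matrix $(\partial_jq_k)$, $A:B=\sum A_{jk}B_{jk}$, and
$\av z_R=(R^2+|z|^2)^{1/2}$. Sums over scales are dyadic. The function
$\zeta\in C_c^\infty(B(0,2))$ is radial and equals one on $B(0,1)$. From
Subsection~\ref{sub:long} on, implicit constants may depend on the critical
element.

\section{Reduction to a critical element of zero momentum}\label{sec:red}
Call $\cM\subset\dot H^1$ \emph{admissible} if it is bounded, weakly closed,
invariant under symmetries, and
\begin{equation}\label{eq:adm}
 \|\nabla|v|\|_2^2>\|v\|_6^6\qquad\text{for all }v\in\cM\setminus\{0\}.
\end{equation}
All the results of the introduction will follow from the next statement.

\begin{theorem}\label{thm:class}
If $\cM$ is admissible, then $S_I(u)\le C(\cM)$ for every solution
$u:I\to\cM$.
\end{theorem}

\subsection{Almost periodic solutions}
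For $0\ne v\in\dot H^1$, define $\lambda=\lambda(v)>0$ by
\[
 \int\frac{|\xi|^2|\hat v|^2}{1+\lambda^2|\xi|^2}\dd\xi
 =\frac12\int|\xi|^2|\hat v|^2\dd\xi .
\]
Let $x(v)$ minimize the strictly convex function
$y\mapsto\int(\av{x-y}_\lambda-|x|)|v|^6\dd x$. These parameters are
continuous in $v$, and $\tilde v=\lambda^{1/2}v(x(v)+\lambda\,\cdot\,)$ is
unchanged when a symmetry is applied to $v$. Along a solution we write
$\lambda(t)$ and $x(t)$.

A nonzero maximal solution is \emph{almost periodic} if $\{\tilde u(t)\}$ is
precompact in $\dot H^1$. The closure $\cK$ of this set is its \emph{hull}. By
the small-data theory, $0\notin\cK$. A \emph{$\cK$-solution} is a maximal
solution $U$ with $\tilde U(t)\in\cK$ for all $t$. The following facts are
standard; cf.\ \cite{KM,KV}.

\begin{lemma}\label{lem:hull}
Let $\cK$ be the hull of an almost periodic solution $u$.
\begin{enumerate}
\item[(a)] Each $v\in\cK$ generates a $\cK$-solution, and all $\cK$-solutions
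are global.
\item[(b)] Along any $\cK$-solution, $|t-s|\le S\lambda(s)^2$ implies
$\lambda(t)\sim_S\lambda(s)$ and $|x(t)-x(s)|\lesssim_S\lambda(s)$.
\item[(c)] Some $\cK$-solution satisfies $\lambda(t)\le1$ for all $t\in\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion of (a) follows from stability. Suppose that a
$\cK$-solution $U$ has $T_+<\infty$. Lifespans are bounded below on $\cK$, so
$\lambda(t)\to0$ as $t\to T_+$. Hence $\|\zeta(\cdot/r)U(t)\|_2\to0$ for each
$r$. By the continuity equation, this norm is Lipschitz in $t$ with constant
$O(1/r)$. Letting $r\to\infty$ gives $U=0$, which is false. The case
$T_->-\infty$ is symmetric. Part (b) now follows from continuity of the flow on
the compact set $[-S,S]\times\cK$.

For each $n$ there is a time $t_n$ such that $\lambda(t)\le2\lambda(t_n)$
whenever $|t-t_n|\le n\lambda(t_n)^2$. Otherwise we could construct times $s_k$
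with $\lambda(s_{k+1})>2\lambda(s_k)$ and $|s_k-s_0|\le n\lambda(s_k)^2$,
contradicting (b). A limit point of $\tilde u(t_n)$ generates a solution with
$\lambda\le2$. Rescaling it proves (c).
\end{proof}

\subsection{The critical element}
We use the nonlinear profile decomposition in the following form, which
requires only boundedness in $\dot H^1$; see \cite{Keraani} and
\cite[Sections~2--3]{KV}. If $u_n(0)$ is bounded, then along a subsequence
\[
 u_n(0)=\sum_{j\le J}g_n^je^{\ii t_n^j\Delta}\phi^j+w_n^J .
\]
Here $g_n^j$ are symmetries with spatial scales $\lambda_n^j$, the parameters
are asymptotically orthogonal, and each $t_n^j$ is zero or tends to
$\pm\infty$. Let $v^j$ be the nonlinear profiles, and put
$v_n^j(t)=g_n^jv^j(t_n^j+t/(\lambda_n^j)^2)$. All but finitely many $v^j$ are
global with finite scattering size. If $S_{[0,T_n]}(v_n^j)$ is bounded in $n$
for each $j$, then $S_{[0,T_n]}(u_n)$ is bounded, and
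\begin{equation}\label{eq:profile}
 \lim_{J\to\infty}\limsup_{n\to\infty}\sup_{t\in[0,T_n]}
 \Bigl\|u_n(t)-\sum_{j\le J}v_n^j(t)-e^{\ii t\Delta}w_n^J\Bigr\|_{\dot H^1}=0 .
\end{equation}
The terms of this expansion are asymptotically orthogonal in $\dot H^1$,
uniformly on $[0,T_n]$.

\begin{lemma}\label{lem:bad}
Let $u_n$ be solutions on $[0,b_n]$ with
$\sup_t\|\nabla u_n(t)\|_2^2\le A+o(1)$ and $S_{[0,b_n]}(u_n)\to\infty$. Along
a subsequence, there is a solution $v$ on an interval $I$, with
$S_I(v)=\infty$, such that each $v(s)$ is a weak limit of $g_nu_n(s_n)$ for
some symmetries $g_n$ and times $s_n\in[0,b_n]$. Moreover, either
$\sup_I\|\nabla v\|_2^2<A$, or
\[
 u_n(0)=g_n^1e^{\ii t_n^1\Delta}\phi^1+o_{\dot H^1}(1)
 \quad\text{with }t_n^1\equiv0\text{ or }t_n^1\to-\infty .
\]
\end{lemma}
\begin{proof}
Consider the finitely many profiles of infinite scattering size. For
$m\in\mathbb N$, let $T_n^m\le b_n$ be the largest time such that
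$S_{[0,T_n^m]}(v_n^j)\le m$ for all of them. Then $S_{[0,T_n^m]}(u_n)$ is
bounded, so $T_n^m<b_n$ for large $n$, and one of these profiles has size
exactly $m$. After a diagonal extraction, the same profile, say $j=1$, does so
for infinitely many $m$ and all $n\ge n(m)$. It follows that
$t_n^1\to s_0\in\{0,-\infty\}$, and that $v=v^1$ has infinite size on
$I=(s_0,T_+(v))$.

Fix $s\in I$ and put $s_n=(\lambda_n^1)^2(s-t_n^1)$. If $m$ is one of the
selected values and $m>S_{(s_0,s]}(v)$, then $s_n\in[0,T_n^m]$ for large $n$.
Apply $(g_n^1)^{-1}$ to \eqref{eq:profile} at time $s_n$. The first profile
gives $v(s)$. The others, and the remainder, tend weakly to zero by
orthogonality of the parameters, since $e^{-\ii\tau\Delta}v^j(\tau)$ is
precompact on intervals of finite scattering size. Hence
$(g_n^1)^{-1}u_n(s_n)\rightharpoonup v(s)$.

A nonzero solution has gradient norm bounded below. If there is a second
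nonzero profile, or if the remainder does not tend to zero, orthogonality
therefore gives $\|\nabla v(s)\|_2^2\le A-c$, with $c>0$ independent of $s$.
\end{proof}

\begin{proposition}\label{prop:crit}
If Theorem~\ref{thm:class} fails, there are constants $0<c_0\le A$ and the hull
$\cK$ of an almost periodic solution such that
\begin{gather}
 \|\nabla v\|_2^2\le A,\qquad \tr\sT(v)\ge c_0\qquad(v\in\cK),\label{eq:H1}\\
 \int p(v)\dd x=0\qquad(v\in\cK\cap L^2).\label{eq:H2}
\end{gather}
\end{proposition}
\begin{proof}
Let $B$ bound $\cM$ in $\dot H^1$. Replace $\cM$ by the set of all $v$ with
$\|\nabla v\|_2\le B$ and $|v|=|w|$ for some $w\in\cM$. By Rellich's theorem,
the new set is admissible. Let $A$ be the infimum of those $A'$ for which the
solutions $u:I\to\cM$ with $\sup_I\|\nabla u\|_2^2\le A'$ have unbounded
scattering sizes. Then $0<A<\infty$.

Consider $\cM$-valued solutions $u_n$ with
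$\sup_t\|\nabla u_n\|_2^2\le A+o(1)$ whose sizes on $t\ge0$ and on $t\le0$ both
diverge. The solution $v$ in Lemma~\ref{lem:bad} is $\cM$-valued, so
$\sup_I\|\nabla v\|_2^2<A$ is impossible. So is $t_n^1\to-\infty$, which would
make the backward size of $u_n$ small. Hence $u_n(0)$ converges modulo
symmetries along a subsequence.

Such a sequence $u_n$ exists by the definition of $A$. By stability, its limit
generates an $\cM$-valued maximal solution with gradient squared at most $A$
and infinite size in both directions. Applying the previous paragraph to time
translates shows that this solution is almost periodic. Its hull $\cK$ is a
compact subset of $\cM\setminus\{0\}$, so \eqref{eq:adm} and the diamagnetic
inequality give \eqref{eq:H1}.

Finally, let $v\in\cK\cap L^2$, and let $U$ be the $\cK$-solution through $v$.
It has infinite size, because $\|U(t)\|_6$ is bounded below. Its Galilean boost
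by $-\int p(v)/\|v\|_2^2$ has the same size and, up to translation, the same
modulus. The squared gradient norm of the boost is smaller by
$|\int p(v)|^2/\|v\|_2^2$ at all times. Minimality of $A$ gives \eqref{eq:H2},
as in \cite[Section~8]{KV}.
\end{proof}

\subsection{Two estimates on long intervals}\label{sub:long}
From now on $\cK$ is as in Proposition~\ref{prop:crit}, $u$ is a
$\cK$-solution with $\lambda(t)\le1$, and $\sT(t)=\sT(u(t))$. Our goal is a
contradiction. For a large parameter $K_1$, the \emph{core} is the ball
$\cC=B(x(t),K_1\lambda(t))$.

\begin{lemma}\label{lem:compact}
There is $K_0$ such that
\begin{equation}\label{eq:coremass}
 \int_{B(x(t),K_0\lambda(t))}|u(t)|^2\gtrsim\lambda(t)^2 .
\end{equation}
As $K_1\to\infty$, uniformly in $t$,
\begin{gather}
 \int_{\R^3\setminus\cC}(|\nabla u|^2+|u|^6)\to0,\qquad
 \frac{|\int_\cC p(u)|^2}{\int_\cC|u|^2}\to0,\label{eq:core}\\
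 \sup_{r\ge K_1\lambda(t)}\int\min\{|\xi|^2,r^{-2}\}\,|\hat u(t,\xi)|^2\dd\xi
 \to0 .\label{eq:freq}
\end{gather}
\end{lemma}
\begin{proof}
Only the second limit in \eqref{eq:core} needs more than compactness. For
$v\in\cK$, set $\kappa_K(v)=|\int_{B_K}p(v)|/\|v\|_{L^2(B_K)}$, where
$B_K=B(0,K)$. If $K\ge K'\ge K_0$, then
\[
 \kappa_K(v)\le\frac{|\int_{B_{K'}}p(v)|}{\|v\|_{L^2(B_K)}}
   +\|\nabla v\|_{L^2(\R^3\setminus B_{K'})}
 \le\kappa_{K'}(v)+\|\nabla v\|_{L^2(\R^3\setminus B_{K'})}.
\]
The first inequality gives $\kappa_K(v)\to0$ when $v\notin L^2$, and
\eqref{eq:H2} does so when $v\in L^2$. The right side is continuous in $v$, so
a finite cover of $\cK$ makes the convergence uniform.
\end{proof}

A compact interval $I$ is \emph{$K$-long} if $|I|\ge K^2\sup_I\lambda^2$.
Starting from such an interval, bisect as long as both halves are $K$-long. The
result is a finite partition into $K$-long intervals $I_j=[t_{j-1},t_j]$, which
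we call the \emph{$K$-partition}. Each $I_j$ contains a time $s$ with
$|I_j|<2K^2\lambda(s)^2$. By Lemma~\ref{lem:hull}(b),
\begin{equation}\label{eq:part}
 |I_j|\sim_K\lambda(t)^2,\qquad |x(t)-x(t_j)|\lesssim_K\lambda(t)
 \qquad(t\in I_j).
\end{equation}
We also need a slowly varying radius much larger than the core. For a large
parameter $K_2$, put
$R(t)^2=\sup_s\{K_2^2\lambda(s)^2-|t-s|/K_2\}$. Again by
Lemma~\ref{lem:hull}(b),
\begin{equation}\label{eq:R}
 K_2\lambda(t)\le R(t)\le C(K_2)\lambda(t),\qquad |\partial_tR^2|\le1/K_2 .
\end{equation}
In particular, as $K_2\to\infty$ with $K$ fixed,
\begin{equation}\label{eq:slow}
 |x(t)-x(t_j)|+|R(t)-R(t_j)|=o(R(t))\qquad(t\in I_j).
\end{equation}

Write $\av\sT_I=|I|^{-1}\int_I\sT(t)\dd t$ and
$\cN(T)=\sup_{|I|=T}\int_I\|u(t)\|_4^4\dd t$. The two main estimates are the
following.

\begin{proposition}[Positivity of the averaged stress]\label{prop:pos}
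For every $\gamma>0$ there is $K$ such that $\av\sT_I\ge-\gamma\,\Id$ for all
$K$-long intervals $I$.
\end{proposition}

\begin{proposition}[Spacetime estimate]\label{prop:mor}
For $T\ge1$, we have $\cN(T)\lesssim T^{1/3}$.
\end{proposition}

\subsection{The local conservation laws}
For a real vector field $q$, let $\cL_q=q\cdot\nabla+\frac12\Div q$. This
operator is skew-adjoint. If $(\ii\partial_t+\Delta)v=-N$ and $q$ is smooth and
bounded together with its derivatives, then
\begin{gather}
 \partial_t|v|^2+2\Div p(v)=-2\Imn(\bar vN),\label{eq:mass}\\
 \frac{\mathrm d}{\mathrm dt}\int q\cdot p(v)
 =2\int Dq:\Ren(\nabla\bar v\otimes\nabla v)
  -\frac12\int(\Delta\Div q)|v|^2-2\Ren\int\bar N\,\cL_qv .\label{eq:mom}
\end{gather}
Moreover,
\begin{equation}\label{eq:press}
 \Ren\int\overline{F(u)}\,\cL_qu=\frac13\int(\Div q)|u|^6 .
\end{equation}
We apply these identities to high-frequency parts of $u$, which lie in $H^1$,
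and to $u$ itself when $q$ has compact support. They hold in integrated form by
regularization, using $\nabla u\in L^2_{t,\rm loc}L^6_x$; see
\cite[Section~2.3]{SZ}.

Our weights have the form $k=\av z_R^{1+a}$ with $0<a<1$. Direct
differentiation gives
\begin{equation}\label{eq:weight}
\begin{aligned}
 D^2k&=(1+a)\av z_R^{a-1}\Bigl(\Id-(1-a)\frac{z\otimes z}{\av z_R^2}\Bigr),\\
 -\Delta^2k&=(1-a^2)\av z_R^{a-3}\Bigl(a(2+a)+\frac{2a(3-a)R^2}{\av z_R^2}
      +\frac{(3-a)(5-a)R^4}{\av z_R^4}\Bigr).
\end{aligned}
\end{equation}

\section{Low-frequency bounds}\label{sec:low}
In this section we show that the positive trace in \eqref{eq:H1} improves the
low-frequency bounds of \cite{SZ} by a power. We start from two known results.
Almost periodic solutions obey the no-waste formulas \cite[Lemma~1.18]{KV}
\begin{equation}\label{eq:nowaste}
 u(t)=-\ii\int_0^\infty e^{-\ii s\Delta}F(u(t+s))\dd s
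     =\ii\int_0^\infty e^{\ii s\Delta}F(u(t-s))\dd s,
\end{equation}
where the integrals converge weakly in $\dot H^1$. By \cite[Lemma~3.1]{SZ}, a
forward global almost periodic solution with $\lambda\le1$ that satisfies the
first formula is bounded in $L^4_x$ for $t\ge0$. No threshold enters that
lemma. Applying it to $u(t)$ and $\bar u(-t)$, we obtain
\begin{equation}\label{eq:L4}
 \sup_{t\in\R}\|u(t)\|_4<\infty,\qquad
 f(t)\coloneqq\|F(u(t))\|_1\le\|u\|_4^2\|u\|_6^3\lesssim\|u(t)\|_4^2 .
\end{equation}
In particular $\cN(T)<\infty$, and $\int_If^2\lesssim\cN(|I|)$.

\begin{lemma}\label{lem:scale}
For $T>0$, we have $\cN(T)\lesssim\sup_{|I|=T}\int_I\lambda(t)\dd t$.
\end{lemma}
\begin{proof}
Let $f_+(t)=\sup_{s>0}s^{-1}\int_t^{t+s}f$. The kernel of
$e^{-\ii s\Delta}P_L$ is $O(\min\{L^3,s^{-3/2}\})$. Hence \eqref{eq:nowaste}
gives the first of the bounds
\begin{equation}\label{eq:fplus}
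 \sup_LL^{-1}\|P_Lu(t)\|_\infty\lesssim f_+(t),\qquad
 \int_If_+^2\lesssim\cN(|I|).
\end{equation}
For the second, use the maximal theorem for averages of length $s\le|I|$. By
Cauchy--Schwarz, the square of any longer average is $O(\cN(|I|)/|I|)$.

Now split $u(t)$ at frequency $1/(K_1\lambda(t))$. The high part satisfies
$\|\cdot\|_4^4\le\|\cdot\|_2\|\cdot\|_6^3\lesssim K_1\lambda(t)$. To the low
part apply \eqref{eq:freq} and the refined Sobolev inequality \cite{GMO}
\[
 \|v\|_4^2\lesssim\|\nabla v\|_2\sup_LL^{-1}\|P_Lv\|_\infty .
\]
This gives $\|u\|_4^4\lesssim K_1\lambda+o(1)f_+^2$. Integrate, and absorb the
last term by taking $K_1$ large.
\end{proof}

\begin{lemma}\label{lem:trans}
Let $\eps=c_0/(4A)\le\frac14$. There is $r_0$ such that, for all $r\ge r_0$,
all $y\in\R^3$ and all intervals $J$,
\[
 \int_J\int_{B(y,r)}|u|^6\dd x\dd t\lesssim|J|\bigl(r|J|^{-4/7}\bigr)^\eps .
\]
\end{lemma}
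\begin{proof}
We may assume $y=0$ and $r\le\Lambda\coloneqq|J|^{4/7}$. Put
$k=\av x_r^{2-\eps}$, $w=\av x_r^{-\eps}$ and $q=\nabla(\zeta(x/\Lambda)k)$.
The cutoff changes the second derivatives of $k$ by $O(\Lambda^{-\eps})$, and
its fourth derivatives by $O(\Lambda^{-\eps}|x|^{-2})$. Hence
\eqref{eq:mom}--\eqref{eq:weight} and Hardy's inequality give
\[
 \frac{\mathrm d}{\mathrm dt}\int q\cdot p(u)
 \ge2(2-\eps)\int w\bigl((1-\eps)|\nabla u|^2-|u|^6\bigr)-C\Lambda^{-\eps}.
\]
Since $|\nabla w^{1/2}|\le\frac\eps2w^{1/2}/|x|$, the Hardy and Sobolev
inequalities give $\|w^{1/2}u\|_6^2\lesssim\int w|\nabla u|^2$. By H\"older's
inequality and \eqref{eq:core},
\[
 \int w|u|^6\lesssim\int w|\nabla u|^2,\qquad
 \int_{\R^3\setminus\cC}w|u|^6\le o(1)\int w|\nabla u|^2 .
\]
On the core, $w=(1+O(K_1/r))w(x(t))$. So for $K_1$ large and $r\ge r_0\gg K_1$,
\eqref{eq:H1} gives
\[
 \int_\cC w\bigl((1-\eps)|\nabla u|^2-|u|^6\bigr)
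 \ge\frac{c_0}2w(x(t))\gtrsim\int_\cC w|\nabla u|^2 .
\]
Altogether,
$\frac{\mathrm d}{\mathrm dt}\int q\cdot p(u)\ge c\int w|u|^6-C\Lambda^{-\eps}$.
Finally, by \eqref{eq:L4},
\[
 \Bigl|\int q\cdot p(u)\Bigr|\lesssim\Lambda^{1-\eps}\|u\|_{L^2(B(0,2\Lambda))}
 \lesssim\Lambda^{7/4-\eps}=|J|\Lambda^{-\eps}.
\]
Integrating over $J$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop:gain}
Let $\delta=\eps/64$. For every $L>0$ and every interval $I$,
\[
 \|P_Lu\|_{L^2_tL^\infty_x(I\times\R^3)}\lesssim L^{1+\delta}\cN(|I|)^{1/2}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:fplus} we may assume that $L$ is small. Put $S=L^{-2-2\delta}$ and
$r=L^{-1-4\delta}$. If $0\le s\le S$ and $|z|\ge r$, then $|z|\gg Ls$. By
nonstationary phase, the kernel of $e^{-\ii s\Delta}P_L$ at $z$ is then
$O_n(L^3(L|z|)^{-n})$ for every $n$, hence $O(L^{10})$. So
\[
 |P_Lu(t,x)|\lesssim L^3\int_0^S\!\int_{B(x,r)}|u(t+s)|^5
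 +L^{10}\int_0^Sf(t+s)\dd s+\int_S^\infty s^{-3/2}f(t+s)\dd s .
\]
We have $rS^{-4/7}\le L^{1/8}$. By Cauchy--Schwarz and Lemma~\ref{lem:trans},
the first term is
\[
 \lesssim L^3S^{1/2}L^{\eps/16}\Bigl(\int_0^S\|u(t+s)\|_4^4\dd s\Bigr)^{1/2},
\]
uniformly in $x$. Now take the $L^2_t(I)$ norm, using Minkowski's inequality
for the last two terms. The result is
$(L^{3+4\delta}S+L^{10}S+S^{-1/2})\cN(|I|)^{1/2}$, and the prefactor is
$O(L^{1+\delta})$.
\end{proof}

\section{A density-dependent vector field}\label{sec:field}
This section is independent of \eqref{eq:nls}. We attach to a density on
$\R^2$ a Lipschitz field that expands wherever the density is large. For
measures of equal mass, $d_2(\mu,\mu')^2$ denotes the infimum of
$\int|x-x'|^2$ over all couplings.

\begin{lemma}\label{lem:static}
Let $\fm,\sigma>0$, and let $\D\subset\R^2$ be the closed disc centered at the
origin with area $\fm/\sigma$. To each compactly supported measure $\mu\ge0$ of
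mass $\fm$ one can assign a $1$-Lipschitz map $y_\mu:\R^2\to\D$ such that
\begin{enumerate}
\item[(i)] $\|y_\mu-y_{\mu'}\|_{L^2(\mu)}\le2d_2(\mu,\mu')$;
\item[(ii)] $\Div y_\mu\ge1$ almost everywhere in any open set on which
$\mu\ge2\sigma\dd x$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: The projection.}
Let $\mathcal Y$ be the set of $\D$-valued $y\in L^2(\mu)$ such that
\begin{equation}\label{eq:cx}
 \int\varphi(y)\dd\mu\le\sigma\int_\D\varphi\dd z
 \qquad\text{for all continuous convex }\varphi:\D\to\R .
\end{equation}
This set is closed and convex, and it contains $0$. Let $y$ be its nearest
point to the identity map, and put $V(x)=x-y(x)$. Then $y$ maximizes
$y'\mapsto\int V\cdot y'\dd\mu$ on $\mathcal Y$.

Kantorovich duality \cite[Chapters~1--2]{Villani} provides a coupling $\gamma$
of $V_\#\mu$ and $\sigma1_\D\dd z$, and a continuous convex $\varphi$ on $\D$,
such that $v\cdot z=\varphi^*(v)+\varphi(z)$ on the support of $\gamma$. Here
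$\varphi=+\infty$ outside $\D$, and $\varphi^*$ is the Legendre transform. Let
$\beta(v)$ be the conditional mean of $z$ given $v$. By Jensen's inequality,
$\beta\circ V\in\mathcal Y$. Therefore
\begin{align*}
 \int V\cdot y\dd\mu&\ge\int V\cdot\beta(V)\dd\mu
 =\int\varphi^*(V)\dd\mu+\sigma\int_\D\varphi\dd z\\
 &\ge\int\bigl(\varphi^*(V)+\varphi(y)\bigr)\dd\mu\ge\int V\cdot y\dd\mu .
\end{align*}
Equality holds throughout. So \eqref{eq:cx} is an equality for this $\varphi$,
and $x-y(x)\in\partial\varphi(y(x))$ for $\mu$-almost every $x$. Thus $y$
agrees $\mu$-almost everywhere with the proximal map
$y_\mu\coloneqq(\Id+\partial\varphi)^{-1}$. This map is defined on all of
$\R^2$, is $1$-Lipschitz, and is the gradient of a convex function. Hence
$Dy_\mu$ is symmetric and $0\le Dy_\mu\le\Id$ almost everywhere.

\emph{Step 2: Stability.}
Let $\pi$ couple $\mu$ and $\mu'$, and write $y=y_\mu(x)$, $y'=y_{\mu'}(x')$.
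By \eqref{eq:cx} for $\mu'$ and the equality for $\mu$,
\[
 \int(x-y)\cdot(y'-y)\dd\pi
 \le\int\varphi(y')\dd\mu'-\int\varphi(y)\dd\mu\le0 .
\]
Adding the same inequality with the roles reversed gives
$\|y-y'\|_{L^2(\pi)}\le\|x-x'\|_{L^2(\pi)}$. Since
$|y_{\mu'}(x)-y'|\le|x-x'|$, this proves (i).

\emph{Step 3: Expansion.}
Put $V=\Id-y_\mu$ on all of $\R^2$. If (ii) fails, both eigenvalues of $Dy_\mu$
are less than one on a subset of positive measure of the given open set. There
$DV$ is invertible, so by the area formula, preimages of null sets under $V$
meet this subset in null sets. The convex function $\varphi^*$ is
differentiable almost everywhere. We can therefore choose a compact subset $Z$
of positive measure such that $\varphi^*$ is differentiable at every point of
$V(Z)$.

On $Z$ we have $y_\mu=\nabla\varphi^*\circ V$. If $(v,z)$ lies in the support
of $\gamma$ and $v\in V(Z)$, then $z=\nabla\varphi^*(v)\in y_\mu(Z)$.
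Consequently
\[
 2\sigma|Z|\le\mu(Z)\le V_\#\mu(V(Z))\le\sigma|y_\mu(Z)|\le\sigma|Z|,
\]
a contradiction.
\end{proof}

\begin{proposition}\label{prop:field}
Let $\varrho:[0,1]\to L^1(\R^2)$ be nonnegative and absolutely continuous, with
constant mass $\fm>0$. Suppose that for almost every $t$,
\[
 \Bigl|\int\phi\,\partial_t\varrho_t\Bigr|\le\kappa\|\nabla\phi\|_{L^2(\varrho_t)}
 \qquad(\phi\in C_c^\infty(\R^2)).
\]
Given $\sigma>0$ and a disc $B$, there are $1$-Lipschitz fields
$Y_t:\R^2\to\R^2$ such that
\[
 |Y_t|\le(\fm/\sigma)^{1/2},\qquad
 \|Y_t-Y_s\|_{L^2(\varrho_s)}\le2\kappa|t-s|,
\]
and $\Div Y_t\ge1$ almost everywhere in any open subset of $B$ on which
$\varrho_t\ge2\sigma$.
\end{proposition}
\begin{proof}
Let $\Pi$ be the nearest-point retraction onto $\overline B$. Put
$\mu_t=\Pi_\#\varrho_t$ and $Y_t=y_{\mu_t}\circ\Pi$. By Lemma~\ref{lem:static},
it suffices to show that $d_2(\mu_s,\mu_t)\le\kappa(t-s)$ for $s<t$.

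Apply the Riesz representation theorem to gradients of test functions on
$(s,t)\times\R^2$. It gives a velocity $V$ with
$\partial_\tau\varrho+\Div(\varrho V)=0$ and
$\int_s^t\int|V|^2\varrho\le\kappa^2(t-s)$. By the superposition principle
\cite[Theorem~8.2.1]{AGS}, $\varrho_\tau$ is the distribution of $X_\tau$ under
a measure carried by integral curves $X$ of $V$. The coupling
$(\Pi X_s,\Pi X_t)$ has cost at most $\kappa^2(t-s)^2$.
\end{proof}

\section{Positivity of the averaged stress}\label{sec:pos}
The field of Proposition~\ref{prop:field} is only Lipschitz, whereas
\eqref{eq:mom} involves three derivatives. We therefore let each frequency of
$u$ see the field mollified at its own wavelength. The frequencies of the core
are kept together and are mollified at scale $R(t)$. Throughout this section we
write $x=(x',x_3)$ and $g^\flat(x')=\int g(x',x_3)\dd x_3$.

\subsection{Smoothed mass and momentum densities}
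Let $\Gamma=c(1+|x|^2)^{-5}$ have integral one, and put
$\Gamma_r=r^{-3}\Gamma(\cdot/r)$. Then
\begin{equation}\label{eq:Gamma}
 \Gamma_r(x+z)\lesssim(1+|z|/r)^{10}\Gamma_r(x),\qquad
 |D^j\Gamma_r|\lesssim_jr^{-j}\Gamma_r,\qquad
 \Gamma_s*\Gamma_r\lesssim\Gamma_r\quad(s\le r).
\end{equation}
For test functions and fields we write $\phi_r=\Gamma_r*\phi$ and
$q_r=\Gamma_r*q$. We also set $\{w\}_r=(\Gamma_r*|w|^2)^{1/2}$. This function
takes comparable values at points within distance $r$ of each other.

Let $m'$ be convolution with $r^{-3}\Phi(\cdot/r)$, where $\Phi$ is a Schwartz
function, and let $m=m'+c\,\Id$. Then
\begin{equation}\label{eq:calc}
\begin{gathered}
 |m'w|+r|\nabla m'w|+\{mw\}_r\lesssim\{w\}_r,\qquad
 |\phi_{2r}-\phi_r|\lesssim r\{\nabla\phi\}_r,\\
 |[m,\phi_r]w|\lesssim r\{\nabla\phi\}_r\{w\}_r,\qquad
 |[m,\cL_q]w|\lesssim\|Dq\|_\infty\{w\}_r .
\end{gathered}
\end{equation}
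These follow from \eqref{eq:Gamma} and Cauchy--Schwarz. For the second, write
$\partial_s\phi_s(x)=-\int\Gamma(z)\,z\cdot\nabla\phi(x-sz)\dd z$. For the
third, the commutator kernel carries the factor $\phi_r(y)-\phi_r(x)$. For the
last, integrate by parts; the differentiated kernel carries the factor
$q(y)-q(x)$.

The next lemma controls the exchange of mass and momentum between frequencies.

\begin{lemma}\label{lem:mixed}
Put $\mathbf F(x')=\|F(u(t,x',\cdot))\|_{L^{6/5}(\R)}$ and
$\beta_s=s^{2/3}\|\Gamma_s^\flat*\mathbf F\|_{L^2(\R^2)}$. If $s\le r$,
$w\in L^2$, and $g=g(x')$ is bounded, then
\begin{equation}\label{eq:mixed}
 \int|F(u)|\,\{g\}_s\{w\}_r\dd x
 \lesssim\beta_s\,s^{-2/3}r^{-1/3}\|g\,\{w\}_r\|_2 .
\end{equation}
Moreover, $\sum_{s\ge K\lambda(t)}\beta_s^2\to0$ as $K\to\infty$, uniformly in
$t$.
\end{lemma}
\begin{proof}
Let $U(x')$ be the $L^2_{x_3}$ norm of $\{w\}_r$. By local constancy, its
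$L^\infty_{x_3}$ norm is $O(r^{-1/2}U)$, so its $L^6_{x_3}$ norm is
$O(r^{-1/3}U)$. The left side of \eqref{eq:mixed} is thus
$\lesssim r^{-1/3}\int\mathbf F\,\{g\}_sU\dd x'$. Local constancy at scale $s$
gives $\{g\}_sU\lesssim\Gamma_s^\flat*(\{g\}_sU)$. Move this convolution onto
$\mathbf F$ and apply Cauchy--Schwarz. It remains to note that, by
\eqref{eq:Gamma},
\[
 \int\{g\}_s^2U^2\dd x'=\int|g|^2\,\Gamma_s*\{w\}_r^2\dd x
 \lesssim\|g\,\{w\}_r\|_2^2 .
\]

By Plancherel's theorem and Sobolev embedding on $\R^2$,
\[
 \int_0^\infty\beta_s^2\,\frac{\dd s}s=c\|\mathbf F\|_{\dot H^{-2/3}}^2
 \lesssim\|\mathbf F\|_{L^{6/5}}^2 .
\]
Hence $(\beta_s)\in L^2(\mathrm ds/s)$ depends continuously on $u(t)$. It is
invariant under symmetries when $s$ is rescaled accordingly, and
$\beta_s\sim\beta_{s'}$ for $s\sim s'$. Compactness of $\cK$ gives the last
assertion.
\end{proof}

Fix a smooth radial function $\vartheta$ that vanishes for $|\xi|\le1$ and
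equals $\pi/2$ for $|\xi|\ge2$. Let $\chi_r$ and $\chi_r'$ be the Fourier
multipliers $\sin\vartheta(r\xi)$ and $\cos\vartheta(r\xi)$, and put
$\psi_r=\chi_r'\chi_{2r}$. Then $\chi_r=\chi_r\chi_{2r}$ and
$\chi_{2r}^2=\chi_r^2+\psi_r^2$. For dyadic $R<1$, the \emph{blocks}
$(m_b,r_b)$ of level $R$ are the high block $(\chi_R,R)$ and the annular blocks
$(\psi_r,r)$ with $R\le r<1$. Thus $\sum_bm_b^2=\chi_1^2$. Put $u_b=m_bu$ and
\[
 \varrho^R=\sum_b\Gamma_{r_b}*|u_b|^2,\qquad
 \bp^R=\sum_b\Gamma_{r_b}*p(u_b),\qquad \sB_q(R,x)=Dq_R(x).
\]
Extend these three objects to nondyadic $R$ by linear interpolation between
consecutive dyadic values.

Suppose now that a $K_3$-long interval has been translated and rescaled to
$[0,1]$, so that $\lambda\le1/K_3$ there. The statements
\eqref{eq:coremass}--\eqref{eq:slow} are scale invariant. We take $K_3$ so
large, depending on $K_2$, that $R(t)\le\frac14$ on $[0,1]$. Write
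$\varrho(t)$ and $\bp(t)$ for the densities of $u(t)$ at level $R(t)$.

\begin{lemma}\label{lem:laws}
The following hold for almost every $t\in[0,1]$, where $o(1)\to0$ as
$K_2\to\infty$, uniformly in $t$ and $K_3$. Part \textup{(a)} holds for every
$t$.
\begin{enumerate}
\item[(a)] $\int|\bp|^2/\varrho=o(1)$.
\item[(b)] There is $\fs(t)\in L^1(\R^3)$ such that, for all smooth
$\phi=\phi(x')$ bounded together with their derivatives,
\[
 \Bigl|\int\phi\,(\partial_t\varrho-\fs)\Bigr|
 \le o(1)\|\nabla\phi\|_{L^2(\varrho)} .
\]
As $K_3\to\infty$, $\sup_t(\|\varrho(t)\|_1+\|\fs(t)\|_1)\to0$.
\item[(c)] For every time-independent bounded Lipschitz field $q$,
\[
 \frac{\mathrm d}{\mathrm dt}\int q\cdot\bp
 =2\sB_q(R(t),x(t)):\sT(t)+o(1)\bigl(\|q\|_\infty+\|Dq\|_\infty\bigr).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
In Steps 1--3, $R$ is a fixed dyadic number within a factor two of $R(t)$. The
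resulting estimates pass to convex combinations. Step 4 accounts for the
variation of $R(t)$. Write $F=F(u)$ and $u^{\rm lo}=(1-\chi_1^2)u$. By
\eqref{eq:freq},
\begin{equation}\label{eq:blocks}
 \|\nabla(u-\chi_Ru)\|_2^2+\|\nabla u^{\rm lo}\|_2^2
 +\sum_{b\text{ annular}}\|\nabla u_b\|_2^2+\sum_br_b^{-2}\|u_b\|_2^2=o(1).
\end{equation}

\emph{Step 1: Kinetic energy.}
The quantity $\int|\bp|^2/\varrho$ is subadditive in the pair $(\varrho,\bp)$
and does not increase under convolution. Also $|p(w)|^2\le|w|^2|\nabla w|^2$.
So the annular blocks contribute $o(1)$. Split the densities of $w=\chi_Ru$,
before convolution, into their parts inside and outside the core. The outer
part contributes at most $\int_{\R^3\setminus\cC}|\nabla w|^2$. For $y\in\cC$,
\[
 \Gamma_R(x-y)=(1+O(K_1/K_2))\Gamma_R(x-x(t)).
\]
Hence the inner part contributes
$O(|\int_\cC p(w)|^2/\int_\cC|w|^2+(K_1/K_2)^2)$. For fixed $K_1$, we may
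replace $w$ by $u$ in both expressions with an error $o(1)$. Then
\eqref{eq:core} proves (a).

\emph{Step 2: Mass.}
By \eqref{eq:mass},
\[
 \frac{\mathrm d}{\mathrm dt}\int\phi\varrho^R
 =2\int\nabla\phi\cdot\bp^R-2\Imn\int F\,\overline{\sum_bm_b(\phi_{r_b}u_b)} .
\]
The first term is acceptable by Step 1. In the second,
\[
 \sum_bm_b(\phi_{r_b}u_b)=\phi_R(u-u^{\rm lo})+e,\qquad
 e=\sum_b\bigl([m_b,\phi_{r_b}]u_b+(\phi_{r_b}-\phi_R)m_bu_b\bigr).
\]
Since $\Imn(F\bar u)=0$, the term $\phi_R(u-u^{\rm lo})$ contributes
$\int\phi\,\fs^R$, where $\fs^R=2\Gamma_R*\Imn(F\overline{u^{\rm lo}})$. Both
$\|\fs^R\|_1\lesssim\|u^{\rm lo}\|_6$ and $\|\varrho^R\|_1=\|\chi_1u\|_2^2$ tend
to zero as $K_3\to\infty$, by \eqref{eq:freq} with $r=1$. Next,
\eqref{eq:calc} gives
\[
 |e|\lesssim\sum_b\sum_{R\le s\le r_b}s\,\{\nabla\phi\}_s\{u_b\}_{r_b}.
\]
Recall that $\sum_b\{u_b\}_{r_b}^2=\varrho^R$. By Lemma~\ref{lem:mixed} and
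Schur's test,
\[
 \int|F||e|\lesssim\sum_b\sum_{R\le s\le r_b}\Bigl(\frac s{r_b}\Bigr)^{1/3}
 \beta_s\|\nabla\phi\,\{u_b\}_{r_b}\|_2
 \le o(1)\|\nabla\phi\|_{L^2(\varrho^R)} .
\]

\emph{Step 3: Momentum.}
Assume $\|q\|_\infty+\|Dq\|_\infty\le1$, so that $|D^jq_r|\lesssim r^{1-j}$ for
$j\ge1$. Apply \eqref{eq:mom} to $u_b$ with the field $q_{r_b}$, and sum over
$b$. By \eqref{eq:blocks}, the linear terms add up to
$2\int Dq_R:\Ren(\nabla\bar u\otimes\nabla u)+o(1)$. The nonlinear term is
$-2\Ren\int\bar F\sum_bm_b\cL_{q_{r_b}}u_b$, and
\[
 \sum_bm_b\cL_{q_{r_b}}u_b=\cL_{q_R}(u-u^{\rm lo})+e',\qquad
 e'=\sum_b\bigl([m_b,\cL_{q_{r_b}}]u_b+\cL_{q_{r_b}-q_R}m_bu_b\bigr).
\]
Since $|q_{r_b}-q_R|\lesssim r_b$, \eqref{eq:calc} gives
$|e'|\lesssim\sum_b\{u_b\}_{r_b}$. By \eqref{eq:mixed} with $g=1$ and $s=r$,
\[
 \int|F||e'|\lesssim\sum_b\beta_{r_b}r_b^{-1}\|u_b\|_2=o(1).
\]
Also $\|\cL_{q_R}u^{\rm lo}\|_6\lesssim\|\nabla u^{\rm lo}\|_2=o(1)$, by
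Bernstein's inequality. Using \eqref{eq:press}, we find
\[
 \frac{\mathrm d}{\mathrm dt}\int q\cdot\bp^R
 =2\int Dq_R:\Bigl(\Ren(\nabla\bar u\otimes\nabla u)-\tfrac13|u|^6\Id\Bigr)+o(1).
\]
The matrix $Dq_R$ is bounded and varies by $O(K_1/K_2)$ on the core. By
\eqref{eq:core}, the right side is $2Dq_R(x(t)):\sT(t)+o(1)$.

\emph{Step 4: The moving radius.}
Suppose that $R(t)\in[R,2R]$ with $R$ dyadic. By \eqref{eq:R}, the
interpolation coefficients have time derivative $O(R^{-2})$. So we must show
that the differences between levels $2R$ and $R$ gain a factor $o(R^2)$.

Put $w=\chi_{2R}u$, $n_1=\chi_R$ and $n_2=\chi_R'$. Then $n_1^2+n_2^2=\Id$ and
$\|w\|_2=o(R)$. Passing from level $2R$ to level $R$ replaces the block $w$ by
$n_1w$ and $n_2w$. Hence
\begin{align*}
 \int\phi\,(\varrho^{2R}-\varrho^R)
 &=\int\bar w\Bigl((\phi_{2R}-\phi_R)w+\sum_i[\phi_R,n_i]n_iw\Bigr),\\
 \int q\cdot(\bp^{2R}-\bp^R)
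 &=\Imn\int\bar w\Bigl(\cL_{q_{2R}-q_R}w+\sum_i[\cL_{q_R},n_i]n_iw\Bigr).
\end{align*}
By \eqref{eq:calc}, the second expression is
$O(R\|w\|_2\|\nabla w\|_2+\|w\|_2^2)=o(R^2)$. The first is
$O(R\|w\|_2\|\nabla\phi\,\{w\}_R\|_2)$. Finally, $\{w\}_R^2\lesssim\varrho^{2R}$,
and $\{w\}_R^2\lesssim\varrho^R$ because $w=\sum_in_i(n_iw)$. So the first
expression is $o(R^2)\|\nabla\phi\|_{L^2(\varrho)}$. This proves (b) and (c),
with $\fs$ the interpolant of $\fs^R$.
\end{proof}

\subsection{Exclusion of a negative eigenvalue}
\begin{proof}[Proof of Proposition~\ref{prop:pos}]
\emph{Step 1: An extremal average.}
Let $\mathcal T_K$ be the closure of the set of averages $\av\sT_I$ over
$K$-long intervals. These compact sets decrease to a compact set $\mathcal T$.
It suffices to show that every element of $\mathcal T$ is nonnegative.

Suppose that some element is negative in a unit direction $\omega$. Let
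$\bar\sT$ maximize $\Psi(X)=|X-Z\,\omega\otimes\omega|^2$ on $\mathcal T$, where
$|\cdot|$ is the Frobenius norm. If $Z$ is large, then $\bar\sT$ is also
negative in the direction $\omega$. Its trace is at least $c_0$. After a
rotation,
\[
 \bar\sT=\operatorname{diag}(\tau_1,\tau_2,\tau_3),\qquad \tau_1<0<\tau_2 .
\]
Fix a small $\theta>0$, and choose $K$ such that
$\Psi\le\Psi(\bar\sT)+\theta^2$ on $\mathcal T_K$. For every $K_3\ge K$ there is
a $K_3$-long interval $I$ with $|\av\sT_I-\bar\sT|\le\theta$ and
$\Psi(\av\sT_I)\ge\Psi(\bar\sT)-\theta^2$. Normalize it to $[0,1]$, and let
$(I_j)$ be its $K$-partition. Then
\[
 \sum_j|I_j|\,|\av\sT_{I_j}-\av\sT_I|^2
 =\sum_j|I_j|\Psi(\av\sT_{I_j})-\Psi(\av\sT_I)\le2\theta^2 .
\]
Therefore
\begin{equation}\label{eq:constant}
 \sum_j|I_j|\,|\av\sT_{I_j}-\bar\sT|\le3\theta .
\end{equation}
We now take $K_2$ large depending on $K$, and then $K_3$ large depending on
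$K_2$.

\emph{Step 2: A conserved planar density.}
We remove the source $\fs$ by storing the mass that has been lost and the mass
that is yet to be gained:
\[
 \hat\varrho_t=\varrho(t)^\flat+\int_0^t(\fs^\flat)_-\dd\tau
              +\int_t^1(\fs^\flat)_+\dd\tau .
\]
Then $\hat\varrho\ge\varrho^\flat$ and
$\partial_t\hat\varrho=(\partial_t\varrho-\fs)^\flat$. By
Lemma~\ref{lem:laws}(b), $\hat\varrho$ satisfies the hypotheses of
Proposition~\ref{prop:field} with $\kappa=o(1)$. Its mass $\fm$ tends to zero
as $K_3\to\infty$.

Fix $\Lambda$ with $\int_{|x|>\Lambda}\Gamma\le\frac16$. By \eqref{eq:coremass}
and \eqref{eq:blocks}, the high block gives
$\varrho(t,x)\gtrsim\lambda(t)^2\Gamma_{R(t)}(x-x(t))$. Consequently,
\[
 \hat\varrho_t(x')\ge c\lambda(t)^2R(t)^{-2}\ge2\sigma
 \qquad\text{for }|x'-x(t)'|<2\Lambda R(t).
\]
By \eqref{eq:R}, $\sigma>0$ can be chosen to depend on $K_2$ but not on $K_3$.
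We may thus assume that $\fm\le\sigma$. Let $Y_t$ be given by
Proposition~\ref{prop:field}, with $B$ containing all these discs.

\emph{Step 3: The virial identity.}
Define
\[
 q^j(x)=\bigl(\tau_1^{-1}Y_{t_j,1}(x'),\ \tau_2^{-1}Y_{t_j,2}(x'),\ 0\bigr),
 \qquad \sB_j=\sB_{q^j}(R(t_j),x(t_j)).
\]
Then $\|q^j\|_\infty+\|Dq^j\|_\infty+|\sB_j|\le C_*$, with $C_*$ depending only
on $\bar\sT$. Moreover, $Dq^j:\bar\sT=\Div Y_{t_j}$. This divergence is at
least $1$ on the disc in Step 2 and at least $-2$ elsewhere. Hence
\begin{equation}\label{eq:main-term}
 \sB_j:\bar\sT\ge\tfrac56-\tfrac26=\tfrac12 .
\end{equation}

Put $M_j=\int q^j\cdot\bp(t_j)$. By Cauchy--Schwarz and
Lemma~\ref{lem:laws}(a), $M_j=o(1)$ for every $j$. Also,
\[
 M_j-M_{j-1}=\int q^j\cdot\bigl(\bp(t_j)-\bp(t_{j-1})\bigr)
            +\int(q^j-q^{j-1})\cdot\bp(t_{j-1}).
\]
The last term is bounded by
\[
 C_*\|Y_{t_j}-Y_{t_{j-1}}\|_{L^2(\hat\varrho_{t_{j-1}})}
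 \Bigl(\int\frac{|\bp(t_{j-1})|^2}{\varrho(t_{j-1})}\Bigr)^{1/2}=o(|I_j|).
\]
For the first term we use Lemma~\ref{lem:laws}(c). The derivatives of
$\sB_{q^j}$ in $R$ and $x$ are $O(1/R)$, so by \eqref{eq:slow} this term equals
$2|I_j|\,\sB_j:\av\sT_{I_j}+o(|I_j|)$. Sum over $j$, and use
\eqref{eq:constant} and \eqref{eq:main-term}. We obtain
$o(1)\ge1-6C_*\theta$, which is false if $\theta$ was chosen small enough.
\end{proof}

\section{The interaction form and the truncation errors}\label{sec:mor}
Let $\delta$ be as in Proposition~\ref{prop:gain}. Fix
\[
 a=\delta/48,\qquad \gamma=ac_0/12,
\]
and let $K$ be given by Proposition~\ref{prop:pos}. We then take $K_1$, $K_2$
and $T$ large, in this order. In this section, $o(1)$ denotes a quantity that
these choices make as small as we wish, uniformly in time. Let $I$ be any
interval of length $T$. It is $K$-long, since $\lambda\le1$. Put
\[
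 \nu=T^{-1/12},\qquad\Lambda=T^2,\qquad
 h=P_{>\nu}u,\qquad l=P_{\le\nu}u,\qquad g=P_{\le\nu}F(u).
\]
Write $\rho=|h|^2$, $p=p(h)$ and $V=p/\rho$, with $V=0$ where $h=0$. We have
$\|h\|_2\lesssim\nu^{-1}$. By \eqref{eq:freq},
$\|\nabla l\|_2+\nu\|h\|_2=o(1)$, so \eqref{eq:coremass} and \eqref{eq:core}
also hold for $h$.

Abbreviate $\av z=\av z_{R(t)}$. Let $k=\av z^{1+a}$, $H=D^2k$ and
$k^\Lambda=\zeta(z/\Lambda)k$. By \eqref{eq:weight},
\begin{equation}\label{eq:H}
 a\av z^{a-1}\Id\le H\le2\av z^{a-1}\Id,\qquad -\Delta^2k\ge a\av z^{a-3}.
\end{equation}
The interaction action is
\[
 M(t)=\iint\nabla k^\Lambda(x-y)\cdot p(x)\rho(y)\dd x\dd y,\qquad
 |M|\lesssim\Lambda^a\nu^{-3}.
\]
Differentiate it using \eqref{eq:mass}--\eqref{eq:press} and the decomposition
$\Ren(\nabla\bar h\otimes\nabla h)=\nabla|h|\otimes\nabla|h|+\rho V\otimes V$.
This gives
\begin{equation}\label{eq:identity}
 M'=2\mathcal B+\mathcal R+\Err+O(\Lambda^{a-1}\nu^{-2}),
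\end{equation}
where
\begin{align*}
 \mathcal B&=\tfrac14Q+\cP
   +\int(H*\rho):\bigl(\nabla|h|\otimes\nabla|h|-\tfrac13|h|^6\Id\bigr),\qquad
 Q=-\iint\Delta^2k(x-y)\rho(x)\rho(y),\\
 \cP&=\frac12\iint(V(x)-V(y))\cdot H(x-y)(V(x)-V(y))\,\rho(x)\rho(y),\\
 \mathcal R&=\frac{\partial_tR^2}2\iint\partial_{R^2}\nabla k(x-y)\cdot
   (V(x)-V(y))\,\rho(x)\rho(y).
\end{align*}
The last term of \eqref{eq:identity} comes from replacing $k^\Lambda$ by $k$ in
these expressions. Indeed, $D^2(k-k^\Lambda)=O(\Lambda^{a-1})$,
$D^4(k-k^\Lambda)=O(\Lambda^{a-3})$ and
$\partial_{R^2}\nabla(k-k^\Lambda)=O(\Lambda^{a-2})$. To write the source term,
put $q=\nabla k^\Lambda*\rho$ and
$q_m(y)=\int\nabla k^\Lambda(x-y)\cdot p(x)\dd x$. Then
\begin{equation}\label{eq:err}
\begin{aligned}
 \Err={}&-\frac23\int(\Div q)(|u|^6-|h|^6)
  +2\Ren\int\bigl(\overline{F(u)}\,\cL_ql-\bar h\,\cL_qg\bigr)\\
 &+2\int q_m\Imn\bigl(\bar lF(u)+\bar hg\bigr).
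\end{aligned}
\end{equation}

\subsection{Coercivity after integration in time}
\begin{proposition}\label{prop:coercive}
For suitable fixed $K_1,K_2$ and all sufficiently large $T$,
\[
 \int_I(2\mathcal B+\mathcal R)\dd t\gtrsim\int_I\lambda(t)^{1+a}\dd t .
\]
\end{proposition}
\begin{proof}
Set $\sA(t)=(H*\rho)(x(t))$ and $w(t)=\int\av{x(t)-y}^{a-1}\rho(y)\dd y$. By
\eqref{eq:H} and \eqref{eq:coremass},
\begin{equation}\label{eq:A}
 aw\,\Id\le\sA\le2w\,\Id,\qquad w\gtrsim\lambda^2R^{a-1}.
\end{equation}

\emph{Step 1: Reduction to the core.}
We claim that
\begin{equation}\label{eq:fixedtime}
 2\mathcal B+\mathcal R\ge2\sA(t):\sT(t)-o(1)w(t).
\end{equation}
First, $|\partial_{R^2}\nabla k|\le\av z^{a-2}$. By Cauchy--Schwarz,
\eqref{eq:H} and \eqref{eq:R}, $|\mathcal R|\le o(1)(\cP+Q)$.

Next consider the last integral in $\mathcal B$. For $x\in\cC$,
\begin{equation}\label{eq:freeze}
 (1-o(1))H(x(t)-y)\le H(x-y)\le(1+o(1))H(x(t)-y).
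\end{equation}
So the core contributes
$\sA:\int_\cC(\nabla|h|\otimes\nabla|h|-\frac13|h|^6\Id)+o(w)$. Outside the
core, the gradient term is at least $a\mathcal D$, where
\[
 \mathcal D=\int_{x\notin\cC}\int\av{x-y}^{a-1}|\nabla|h|(x)|^2\rho(y)\dd y\dd x .
\]
For each $y$, apply Sobolev's inequality to $\av{\cdot-y}^{(a-1)/2}|h|$.
Together with H\"older's inequality and \eqref{eq:H}, this gives
\[
 \int_{x\notin\cC}\int\av{x-y}^{a-1}|h(x)|^6\rho(y)\dd y\dd x
 \lesssim\|h\|_{L^6(\R^3\setminus\cC)}^4(\mathcal D+w+Q).
\]
The prefactor is $o(1)$. Hence the exterior potential term is absorbed by
$a\mathcal D$ and $Q$, up to $o(w)$.

It remains to bound $\cP$ from below. Let $\bar V=\int_\cC p/\int_\cC\rho$ and
$\Sigma=\int_\cC\rho\,(V-\bar V)\otimes(V-\bar V)$. For every constant vector
$V_0$, we have $\int_\cC\rho\,(V-V_0)\otimes(V-V_0)\ge\Sigma$. Moreover,
\[
 \frac12\iint_{\cC\times\cC}(V(x)-V(y))\otimes(V(x)-V(y))\,\rho(x)\rho(y)
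 =\Sigma\int_\cC\rho .
\]
In $\cP$, keep only the pairs with at least one point in $\cC$. Apply the first
fact, with \eqref{eq:freeze}, to pairs with exactly one point there. Apply the
second to pairs in $\cC\times\cC$, where $H$ is constant up to a factor
$1+o(1)$. We obtain $\cP\ge(1-o(1))\sA:\Sigma$. By the second limit in
\eqref{eq:core}, $\Sigma=\int_\cC\rho V\otimes V+o(1)$. Adding the core terms
gives $\sA:\sT+o(w)$, and \eqref{eq:fixedtime} follows.

\emph{Step 2: Averaging.}
Let $(I_j)$ be the $K$-partition of $I$. We claim that on $I_j$,
\begin{equation}\label{eq:Aslow}
 |\sA(t)-\sA(t_j)|+|w(t)-w(t_j)|=o(w(t_j)).
\end{equation}
Let $\Phi$ be $\av z^{a-1}$ or an entry of $H$. Then
$|\nabla\Phi|+|\partial_R\Phi|\lesssim R^{-1}\av z^{a-1}$. By \eqref{eq:slow},
we may freeze the center and the radius at time $t_j$, with a relative error
$o(1)$. The source in the continuity equation for $h$ is
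$2\Imn(\bar lF(u)+\bar hg)$. Its $L^1$ norm is
$O(\|l\|_6+\nu\|h\|_2)=o(1)$. Hence, by Cauchy--Schwarz and \eqref{eq:A},
\[
 \Bigl|\frac{\mathrm d}{\mathrm dt}\int\Phi(x(t_j)-y)\rho(t,y)\dd y\Bigr|
 \lesssim R^{-1}w^{1/2}R^{(a-1)/2}+o(1)R^{a-1}=o(w\lambda^{-2}).
\]
Gronwall's inequality and \eqref{eq:part} give \eqref{eq:Aslow}.

By Proposition~\ref{prop:pos}, the matrix $\av\sT_{I_j}+\gamma\Id$ is
nonnegative, and its trace is at least $c_0$. So \eqref{eq:A} yields
\[
 \sA(t_j):\av\sT_{I_j}\ge(ac_0-6\gamma)w(t_j)=\tfrac12ac_0w(t_j).
\]
With \eqref{eq:fixedtime} and \eqref{eq:Aslow}, this gives
$\int_I(2\mathcal B+\mathcal R)\ge\frac12ac_0\int_Iw$. Finally, once $K_2$ is
fixed, $w\gtrsim\lambda^{1+a}$ by \eqref{eq:A} and \eqref{eq:R}.
\end{proof}

\subsection{The source term}
\begin{proposition}\label{prop:err}
We have $\int_I|\Err|\dd t\lesssim\Lambda^a\nu^\delta\cN(T)$.
\end{proposition}
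\begin{proof}
For $j=1,2,3$, we have $|D^jk^\Lambda|\lesssim\Lambda^a|z|^{1-j}$. In
particular, $\|q\|_\infty\lesssim\Lambda^a\nu^{-2}$. Let $\Theta$ be $q_m$ or an
entry of $Dq$. It is a convolution of $\nabla k^\Lambda$ with $p$ or
$\nabla\rho$. These densities are $O(\nu^{-1})$ in $L^1$ and $O(\nu^{-1/2})$ in
$L^{6/5}$. By the Hardy--Littlewood--Sobolev inequality,
\[
 \|\Theta\|_\infty\lesssim\Lambda^a\nu^{-1},\qquad
 \|\nabla\Theta\|_6+\|D^2\Theta\|_2\lesssim\Lambda^a\nu^{-1/2}.
\]
Bernstein's inequality gives $\|D^jg\|_s\lesssim\nu^{j+3-3/s}f$. Expanding the
derivatives and using H\"older's inequality, we find
\[
 \|\Delta(\cL_qg)\|_1+\|\Delta(q_mg)\|_1\lesssim\Lambda^a\nu f .
\]
In the two terms of \eqref{eq:err} that contain $g$, write
$h=\Delta\Delta^{-1}h$ and integrate by parts. For the other terms, use
$\|F(u)\|_1=f$ and $\||u|^6-|h|^6\|_1\lesssim\|l\|_\infty f$. The result is
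\begin{align*}
 |\Err|&\lesssim\Lambda^af\bigl(\nu^{-2}\|\nabla l\|_\infty
   +\nu^{-1}\|l\|_\infty+\nu\|\Delta^{-1}h\|_\infty\bigr)\\
 &\lesssim\Lambda^af\sum_L\min\Bigl\{\frac L\nu,\frac\nu L\Bigr\}
   L^{-1}\|P_Lu\|_\infty .
\end{align*}
Now apply Cauchy--Schwarz in time and Proposition~\ref{prop:gain}, and sum over
$L$.
\end{proof}

\section{The spacetime estimate and the proof of the theorems}\label{sec:end}
\begin{proof}[Proof of Proposition~\ref{prop:mor}]
By \eqref{eq:L4}, we may assume that $T$ is large. Integrate
\eqref{eq:identity} over $I$, and use Propositions~\ref{prop:coercive}
and~\ref{prop:err}. Since $T\Lambda^{-1}\nu^{-2}\le1$, we get
\[
 \int_I\lambda^{1+a}\dd t
 \lesssim T^{2a}\bigl(T^{1/4}+T^{-\delta/12}\cN(T)\bigr),
\]
uniformly over intervals of length $T$. Now
$\lambda\le T^{-1}+T^a\lambda^{1+a}$, so Lemma~\ref{lem:scale} gives
\[
 \cN(T)\lesssim T^{1/4+3a}+T^{3a-\delta/12}\cN(T).
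\]
Here $3a=\delta/16$ and $\cN(T)<\infty$, so the last term can be absorbed.
Finally, $\frac14+3a\le\frac13$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Suppose that the theorem fails, and let $u$ be the solution fixed in
Subsection~\ref{sub:long}. By Proposition~\ref{prop:mor} and Cauchy--Schwarz,
$\int_If\lesssim|I|^{2/3}$ for $|I|\ge1$. Let $0<L'<L\le1$ and
$P=P_{\le L}-P_{\le L'}$. Pairing the two formulas in \eqref{eq:nowaste} and
using the dispersive estimate, we obtain
\begin{align*}
 \|Pu(t)\|_2^2&\lesssim\int_0^\infty\!\!\int_0^\infty
 \min\{L^3,(s+s')^{-3/2}\}f(t+s)f(t-s')\dd s\dd s'\\
 &\lesssim\sum_{S\gtrsim L^{-2}}S^{-3/2}S^{4/3}\lesssim L^{1/3}.
\end{align*}
Letting $L'\to0$ shows that $u(t)\in H^1$ and
$\|P_{\le L}u(t)\|_2^2\lesssim L^{1/3}$, uniformly in $t$.

By \eqref{eq:coremass}, $\|u(t)\|_4^4\gtrsim\lambda(t)$. So
Proposition~\ref{prop:mor} provides times $t_n$ with $\lambda(t_n)\to0$. For
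fixed $L$, \eqref{eq:freq} gives $\|P_{>L}u(t_n)\|_2\to0$. The conserved mass
of $u$ is therefore $O(L^{1/3})$ for every $L\le1$. Thus $u=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The solution takes values in
\[
 \cM=\{v:\|v\|_6\le b,\ \|\nabla v\|_2^2\le2E_0+b^6/3\}.
\]
This set is admissible by \eqref{eq:sob}, applied to $|v|$.
Theorem~\ref{thm:class} gives the bound on $S_I(u)$. For (i), take
$b=G^{-1/3}B$ and $E_0=B^2/2$. For (ii), apply the bound on $[t_0,T_+)$ with
$t_0$ close to $T_+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Let $\cM$ be the set of all weak limits of $g_nu(t_n)$, where $t_n\to T_+$ and
the $g_n$ are symmetries. It is bounded and invariant under symmetries. It is
weakly closed, because the weak topology is metrizable on bounded sets. Choose
$t_n\to T_+$ and $b_n<T_+-t_n$ with $S_{[t_n,t_n+b_n]}(u)\to\infty$.
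Lemma~\ref{lem:bad}, applied to $u(t_n+\cdot\,)$, gives an $\cM$-valued
solution of infinite scattering size. By Theorem~\ref{thm:class}, some nonzero
$v\in\cM$ violates \eqref{eq:adm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:end}]
Suppose that $u$ does not scatter forward. By Theorem~\ref{thm:main}(ii) and
\eqref{eq:sob}, both $\|u(t)\|_6^6$ and $\|\nabla u(t)\|_2^2$ tend to $G$ along
a sequence of times. Hence $E(u)=E(W)$. Chen and Wang \cite[Theorem~1.1]{ChW}
proved that a solution with this energy and $\|\nabla u_0\|_2\le\|\nabla W\|_2$
either scatters in both directions or is, up to the stated transformations, one
of $W$, $W^-$ and $\overline{W^-(-t)}$. The last of these scatters forward.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:data}]
We follow \cite{DR}. Put $z(t)=\|xu(t)\|_2$ and $X(t)=\|u(t)\|_6^6$. Then
$zz'=2\int x\cdot p(u)$. By Cauchy--Schwarz and \eqref{eq:sob},
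\[
 2E(u)+\tfrac13X-\tfrac14(z')^2=\|\nabla u\|_2^2-\tfrac14(z')^2
 \ge\|\nabla|u|\|_2^2\ge G^{2/3}X^{1/3}.
\]
The virial identity $(z^2)''=8(\|\nabla u\|_2^2-X)$ then gives
$zz''\ge4(G^{2/3}X^{1/3}-X)$. So $z'(t)\ge z'(0)\ge0$ as long as $X\le G$.
During that time,
\[
 G^{2/3}X^{1/3}-\tfrac13X\le2E(u)-\tfrac14z'(0)^2<\tfrac23G .
\]
The left side equals $\frac23G$ at $X=G$. By continuity,
$\sup_{[0,T_+)}X<G$, and Theorem~\ref{thm:main}(ii) applies.
\end{proof}

\end{document}
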